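# Residual irreducibility of polarized automorphic Galois representations for almost all primes

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let F be a totally real or imaginary CM field, and π a regular algebraic, polarizable, cuspidal automorphic representation of GL_n(𝔸_F). Let (ρ_λ) be its compatible system, ℓ the residue characteristic of λ, and ρ̄_λ the semisimplified reduction over 𝔽̄_ℓ.

It is conjectured that ρ̄_λ is irreducible, even on G_{F(ζ_ℓ)}, for all but finitely many λ [LTXZZ, Conjecture 4.2.1(1),(2)]. This is the automorphic analogue of Serre's theorem on elliptic curves, and a standard hypothesis in automorphy lifting theorems.

**Previous results.** The conjecture is known in the following cases:

- n ≤ 3, or irreducible monodromy of type A (Serre, Ribet, Dimitrov, Blasius–Rogawski, Hui; see [Hu]);
- n ≤ 6 and F = ℚ, using Serre's modularity conjecture [Hu];
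- π has a supercuspidal component [LTXZZ].

For general π, even the irreducibility of ρ_λ for almost all λ is known only for n ≤ 6 [Hu]. In higher dimension there are density results. Irreducibility holds for a set of ℓ of positive density [PT]. It holds for a set of density one if the weight is extremely regular [BLGGT], or if 4 ∤ n or n is four times a prime [FW, Da].

**Theorem A.** *Suppose that n is divisible by none of 7, 16 and 27. Then the restriction of ρ̄_λ to G_{F(ζ_ℓ)} is irreducible for all but finitely many λ.*

There is no condition on F, the weight, or the ramification. The theorem is new for n = 4, 5, 6 over general F. For n ≥ 8 even its consequence for ρ_λ is new, and for n = 24, 36, 40, … so is the density-one statement. The main step holds in every dimension.

**Theorem B.** *Let n ≥ 4. Suppose that for one λ₀ the projective image of ρ_{λ₀} is Zariski dense in the image of Sp_n or SO_n in PGL_n. Then, for all but finitely many λ, the subgroup of ρ̄_λ(G_F) generated by its elements of order ℓ acts irreducibly.*

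I do not prove the conjecture for all n. The numerical condition in Theorem A serves to exclude exceptional and half-spin tensor factors in the monodromy.

**Method.** Ramakrishnan [Ra] refutes a decomposition whose summands are not known to exist on the other side of the Langlands correspondence. He cancels the unknown summands in an identity between objects that do exist on both sides, and carries that identity across. We apply his idea to the identity

(a ⊕ b) ⊕ (a′ ⊕ b′) ≅ (a′ ⊕ b) ⊕ (a ⊕ b′).  (1.1)

If ρ̄_λ is reducible, we construct four distinct cusp forms whose Galois representations are the four brackets. This contradicts Jacquet–Shalika, and we never need a or b to be automorphic.

The four forms lie in a Taylor–Wiles family. The exterior square of the family occurs in the cohomology of a Shimura variety, and this forces the family to have a self-dual lattice (§4). For well chosen auxiliary primes, such a lattice forces suitable members of the family to split (§5). The passage from Theorem B to Theorem A follows the strategy of [FW], with an Euler characteristic argument supplying the oddness that was missing there.

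## 2. Tools

"Large ℓ" means outside a finite set depending only on the compatible systems, and never on auxiliary primes. We freely use [BLGGT, Theorem 2.1.1]: our systems are pure, regular, polarized and totally odd, and satisfy local-global compatibility.

**(T1) Envelopes** ([Hu, §3 and Theorem 4.1], [No]). Let (r_λ) be a finite sum of such systems, and G⁺ ⊂ r̄_λ(G_F) the subgroup generated by the elements of order ℓ. There is a finite Galois extension L/F with the following properties for large ℓ.

- The group r̄_λ(G_L) lies in a connected reductive group acting semisimply.
- This group and its derived group **S** have the same formal characters as the connected monodromy group of any r_{λ₀} and its derived group.
- G⁺ is a perfect subgroup of **S**, and any polynomial of bounded degree vanishing on G⁺ vanishes on **S**.

**(T2) Small modules** [Gu]. A faithful representation in characteristic ℓ, of dimension at most ℓ−2, of a finite group with no nontrivial normal ℓ-subgroup is semisimple.

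**(T3) Fontaine–Laffaille theory** (see [CHT, §2.4.1]). Call a finite Galois module *FL* if above ℓ it is Fontaine–Laffaille, up to Tate twist, with weights bounded independently of ℓ. This property is stable under sums, subquotients, duals and tensor products, and can be checked after unramified base change.

Call a function *FL* if above ℓ it is a linear combination of matrix coefficients of FL modules. Products of FL functions are FL, and a module is FL exactly when its matrix coefficients are. The FL classes form a right exact local functor H¹_f, and dim H¹_f − dim H⁰ is the number of negative weights.

**(T4) Pseudocharacters** [BC, §§1.4, 1.5, 1.8]. Let A be a complete normal noetherian local domain with n! invertible. Let T be an A-valued pseudocharacter reducing to a sum of distinct absolutely irreducible σ_i, of dimensions n_i. Suppose T is invariant under an anti-involution † which induces the adjoint for a symmetric form on each σ_i.

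The faithful quotient algebra ℰ consists of the block matrices over Frac A whose (i,j) block has entries in a fractional ideal I_ij. Here I_ii = A, and I_ij I_ji ⊂ 𝔪_A for i ≠ j. The block idempotents e_i can be chosen †-invariant. Modulo an ideal J, the pseudocharacter T is a sum of lifts of the σ_i exactly when J contains all these products I_ij I_ji. The lifts are then the diagonal blocks.

It follows that (Frac A)ⁿ is a direct sum of absolutely irreducible modules P, each a sum of blocks. Moreover † is the adjoint for a form ⊥ d_i β_i, with β_i symmetric and unimodular on A^{n_i}. This form is unique up to a scalar on each P. Applying † gives

d_i I_ij = d_j I_ji.  (2.1)

Hence, after rescaling block i by d_i^{-1/2}, the form is unimodular and every off-diagonal entry has its square in 𝔪_A.

## 3. The residual representation

Sections 3–5 prove Theorem B. Twist and make a solvable base change; cuspidality persists because the monodromy at λ₀ is connected and irreducible modulo scalars. We obtain a conjugate self-dual Π over an imaginary CM field F containing an imaginary quadratic field. We may assume that F/F⁺ is unramified at all finite places, and that Π is unramified outside a finite set Σ of split places.

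Write r = r_λ for its Galois representation. Then r^c ≅ r^∨ ⊗ μ, where μ = ε^{1−n} and ε is the cyclotomic character. Also r ≅ r^∨ ⊗ ν for an algebraic Hecke character ν, since this holds at λ₀. Let k be a sufficiently large finite field of characteristic ℓ, and put 𝒪 = W(k).

**Lemma 1.** *For large ℓ we have r̄ = σ₁ ⊕ … ⊕ σ_s, with the following properties.*

1. *The σ_i are absolutely irreducible and distinct on G⁺. At most one has dimension one. Each is polarized and totally odd with multiplier μ̄.*
2. *For i ≠ j, the module W_ij = Hom(σ_j, σ_i) is absolutely irreducible and determines {i,j}.*
3. *Over any fixed finite extension of F, every constituent of ad r̄ has determinant of bounded order.*
4. *The elements of G⁺ with distinct eigenvalues span 𝔡 = ⊕ End σ_i.*

*Proof.* The weights of **S** are ±w₁, …, ±w_m, together with 0 if n is odd, where the w_a are independent. The weights of an **S**-constituent sum to zero, so they are stable under negation. The ranks of the images of **S** in its constituents therefore add up to m, and **S** is the product of these images. With (T1), this gives (2), (4) and the first two assertions of (1), once we know that G_F preserves each constituent. Assertion (3) holds because r̄(G_L) ⊂ 𝔾_m·**S**.

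The group Gal(L/F) permutes the constituents. The projective monodromy at λ₀ is connected. So each element of Gal(L/F) is the Frobenius of a fixed prime 𝔮 for which r(Frob_𝔮)^{n!} has distinct eigenvalues. These stay distinct modulo λ for large ℓ, so the permutation is trivial. In particular σ_i ≅ σ_i^∨ ⊗ ν̄.

We have r^c ≅ r ⊗ η with η = μ/ν. Thus at λ₀ the projective representation extends to G_{F⁺}, with values in PGSp_n or PGO_n. On each component of these groups, the 2n-th power of a general element has at least n−1 distinct eigenvalues. Hence there is a fixed inert prime 𝔮 such that r(Frob_𝔮)ⁿ has at least n−1 distinct eigenvalues. Taking determinants gives η(Frob_𝔮)ⁿ = 1.

Suppose σ_i^c ≅ σ_j^∨ ⊗ μ̄ ≅ σ_j ⊗ η̄ with j ≠ i. Then n_i = n_j ≥ 2, and r̄(Frob_𝔮)ⁿ has at most n−2 distinct eigenvalues. This is impossible for large ℓ, so each σ_i is polarized.

Finally, after extending scalars r has a self-dual lattice. Its reduction is the orthogonal sum of the σ_i, so their pairings are symmetric. ∎

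**Lemma 2.** *For w ∈ Σ and large ℓ, we have H⁰(F_w, ad r̄(1)) = 0.*

*Proof.* We may make a fixed solvable base change. Caraiani [Ca] constructs a proper Shimura variety X of dimension 2n−2, with a coefficient sheaf ℒ, having these properties:

- The semisimplified Π-part of its middle cohomology is a nonzero multiple of a twist of r ⊗ r.
- Its model above w is étale locally a product of two strictly semistable schemes.
- The closed strata Z of the special fibre are smooth and projective, and the Π-part of H^j(Z, ℒ) vanishes for j ≠ dim Z.

The groups H^j(Z, ℒ) are cut out by algebraic correspondences from the cohomology of abelian schemes over Z. Their Hecke and Frobenius eigenvalues lie in sets independent of λ [KM], and they are torsion-free for large ℓ [Ga]. So for large ℓ the vanishing also holds modulo λ, after localizing at the maximal ideal of Π.

Consider the monodromy filtration on the perverse nearby cycles of ℒ/λ. Its i-th graded piece is a sum of sheaves (ℒ/λ)|_Z[dim Z](−j) with dim Z + 2j = 2n−2+i. Indeed, the divisors in the special fibre define a smooth Hecke-invariant map to a product of two standard semistable models, modulo tori. There the assertion follows from the integral computation in [Sa], the Künneth formula, and the Clebsch–Gordan rule, which is valid for ℓ > 2n.

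The localized weight spectral sequence therefore degenerates. After twisting we obtain a global Galois module D with the same constituents as ad r̄. Its Frobenius eigenvalues above w are reductions of a fixed finite set of Weil numbers. So for large ℓ it is graded by weight, and the monodromy operator gives isomorphisms N^i: D_i → D_{−i} for i ≥ 0. Call a module with this property *pure*.

Now argue as in [TY]. Let D′ be an irreducible global submodule of D. Then N^i is injective on D′_i. By Lemma 1(3), the weights of D′ sum to zero for large ℓ. Hence D′ and D/D′ are pure. By induction all constituents of D are pure, and so is the semisimple module ad r̄. Thus N is injective in weight 2, which proves the lemma. ∎

From now on ℓ is large and we assume, for a contradiction, that s ≥ 2.

## 4. A self-dual family

A *Taylor–Wiles element* is an element g ∈ G_{F(ζ_{ℓ^∞})} such that r̄(g) has distinct eigenvalues. Fix such elements g₁, …, g_q, with q ≥ 2. Let p_{t,a}, for 1 ≤ a ≤ n, be the eigenprojections of r̄(g_t).

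Let Λ = 𝒪[[ℤ_ℓ^{qn}]], with group generators δ_{t,a} and maximal ideal 𝔪. Put 𝒪′ = 𝒪[ζ_ℓ] and ϖ = ζ_ℓ − 1. For y ∈ 𝔽_ℓ^{qn}, define χ_y: Λ → 𝒪′ by δ_{t,a} ↦ ζ_ℓ^{y_{t,a}}.

**Proposition 3.** *Let M₀/F⁺ be a finite Galois extension containing F(ζ_ℓ) and the field cut out by r̄. There is a set Q = {v₁, …, v_q} of primes, with Frobenius elements g_t in M₀, having the following properties. Here τ_t is a generator of tame inertia at v_t, normalized by ζ_ℓ.*

*(a) There is a polarized FL lift* **r** *of r̄ to Λ/(ℓ, 𝔪⁴), unramified outside Σ, Q and ℓ. The element τ_t acts by δ_{t,a} on the Frobenius eigenline lifting p_{t,a}.*

*(b) For each y ∈ 𝔽_ℓ^{qn} there is a cuspidal conjugate self-dual Π_y, of the same weight as Π and unramified outside Σ and Q. Its Galois representation r_y has trace in 𝒪′, congruent modulo ϖ⁴ to χ_y(tr* **r***). The element τ_t acts on the corresponding eigenlines by χ_y(δ_{t,a}).*

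We need a uniqueness statement for lattices.

**Lemma 4.** *Let H and H′ be representations of a group on lattices over a complete discrete valuation ring of characteristic zero and odd residue characteristic or residue characteristic zero. Suppose that they have the same character, and carry perfect pairings inducing the same anti-involution of the group ring. Suppose that their residual constituents are distinct, absolutely irreducible and self-dual. Then H ≅ H′.*

*Proof.* In the image of the group ring in End H × End H′, lift the residual block idempotents to self-adjoint idempotents f_i [BC, §1.8], and lift matrix units in each block. Every submodule of a generic fibre is a sum of blocks, so its orthogonal is a complement. Thus the generic fibres are semisimple, and there is an isomorphism φ between them.

The matrix units show that φ(f_i H) = z^{a_i} f_i H′, where z is a uniformizer. On each irreducible summand φ multiplies the pairing by a scalar. By perfectness, a_i is constant on that summand. Rescale φ. ∎

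### The Shimura variety

Let U be the unitary group of the hermitian form diag(a, a, 1, …, 1), where a ∈ F⁺ is negative at exactly one real place. It is unramified at all inert places. Its Shimura variety Sh is proper over F, of dimension 2(n−2). Let ξ be the coefficient system attached to the weight of Π. All levels will be hyperspecial at inert places. We use the following known results.

**(S1)** Each Hecke eigensystem in H*(Sh, ξ) has a base change, which is an isobaric sum of conjugate self-dual discrete representations. Base change is compatible with the local components at split and at unramified places.

**(S2)** Let Π′ be conjugate self-dual and cuspidal, of the weight of Π, and unramified at inert places. Its isotypic part lies in the middle degree. It is the tensor product of the invariants of the split local components of Π′ with one Galois module R. After a fixed Tate twist, R^{ss} ≅ ∧²r(Π′).

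**(S3)** Conjugation of coordinates induces an automorphism of the tower Sh that is semilinear for c ∈ Gal(F/F⁺). It carries ξ to ξ^∨, and acts at split places by g ↦ ᵗg⁻¹ up to conjugacy.

For (S1) and the multiplicity in (S2), see [Lab, §5] and [KMSW]. The Galois action is Kottwitz's formula for stable parameters [Ko, SS, KSZ]. For (S3), see [MS, BG].

### Proof of Proposition 3

**Step 1: free modules.** Take the newvector level at Σ, and hyperspecial level elsewhere. For large ℓ the stabilizers have order prime to ℓ, the cohomology is torsion-free, and no other eigensystem in it is congruent to Π. So the localized cohomology modulo λ lies in one degree and has dimension n(n−1)/2.

For each N, choose distinct primes v_{t,N} with Frobenius g_t in M₀(ζ_{ℓ^N}). Impose the usual Taylor–Wiles level at these primes, with diamond group Δ_N = (ℤ/ℓ^N)^{qn}. Localize at Π and at the chosen orderings of the eigenvalues. At Iwahori level the localized cohomology is the same as at the original level, by the local computation in [ACC+, §6.5]. Hence the localized complex is a single free 𝒪[Δ_N]-module ℋ_N, of rank n(n−1)/2. We apply the Tate twist of (S2).

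Poincaré duality and (S3) pair ℋ_N perfectly with the c-conjugate of the analogous module for the opposite Iwahori subgroups. This uses that the level away from the v_{t,N} is conjugate to its image under (S3).

Averaging over the opposite Iwahori subgroups identifies that module with ℋ_N. It is enough to check this modulo 𝔪. There the Iwahori–Hecke algebra is k[ℤⁿ ⋊ S_n], and the averaging map is invertible and commutes with ℤⁿ. Thus ℋ_N has a perfect pairing satisfying ⟨gx, cgc·x′⟩ = μ(g)²⟨x, x′⟩.

**Step 2: cuspidality.** Let χ be a character of Δ_N. Suppose an eigensystem in ℋ_N ⊗ χ has non-cuspidal base change. Its Frobenius eigenvalues at v_{1,N} are distinct modulo λ, and this prime has norm 1 modulo ℓ. So there are no Speh summands.

After twisting by a fixed character, each cuspidal summand descends to a definite unitary group of smaller rank [Lab]. Its weight, and its level away from the v_{t,N}, are bounded independently of ℓ. The local computation of Step 1 shows that its residual eigensystem also occurs at level prime to the v_{t,N}.

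So Π is congruent to one of finitely many non-cuspidal isobaric representations, from a list independent of ℓ. By [JS] this is impossible for large ℓ.

By (S2) and the rank of ℋ_N, each χ therefore contributes exactly one cuspidal Π_χ. Write r_χ for its Galois representation. The Hecke operators act on ℋ_N through 𝒪[Δ_N]. They give a pseudocharacter T_N interpolating the r_χ, and ℋ_N has character ∧²T_N.

**Step 3: passage to the limit.** The Galois actions at level N factor through a pro-ℓ extension of a fixed number field, ramified at boundedly many primes. So the relevant quotients of G_{F⁺} have boundedly many generators. Write them as quotients of one group Φ, the free profinite product of ⟨c⟩ and a finitely generated free group. Let Φ₀ ⊂ Φ correspond to G_F.

Over each Λ/𝔪^m, the group Φ₀ has only finitely many representations and pseudocharacters of a given dimension. After passing to a subsequence we obtain:

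- a pseudocharacter T: Λ[[Φ₀]] → Λ, invariant under g^† = μ(g)cg⁻¹c;
- a free Λ-module ℋ with character ∧²T and a perfect pairing;
- elements τ_t ∈ Φ₀ with characteristic polynomial ∏_a (X − δ_{t,a}).

Apply (T4) to T.

**Step 4: monodromy in height at most one.** Let 𝔭 ⊂ Λ have height at most one, and let P̄ run over the constituents of T modulo 𝔭. They are sums of blocks, so they are self-dual. We claim that their joint monodromy group is ∏ GL(P̄).

For t = 1 or t = 2, the δ_{t,a} are multiplicatively independent modulo 𝔭. Otherwise 𝔭 would have height at least two. So the monodromy group contains a maximal torus of GL_n. Its identity component is then a product of groups GL(Z), and has index dividing n!.

The preimage Φ′ ⊂ Φ₀ of this component has residual image containing G⁺. So the subalgebra of ℰ generated by Φ′ contains lifts of matrix units for every σ_i. Each Z is determined by which of the resulting block idempotents are nonzero on it. Conjugation by Φ₀ preserves the conjugacy classes of these idempotents in that subalgebra. Hence each Z is Φ₀-stable, which proves the claim.

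Consequently the constituents of ∧²T modulo 𝔭 are the nonzero ∧²P̄ and the P̄ ⊗ P̄′. They are distinct, absolutely irreducible and self-dual.

**Step 5: the d_i are squares.** Let 𝔭 have height one, with valuation v and uniformizer z. Let A′ be obtained by adjoining √z to the completion of Λ_𝔭. By (2.1), the lattice

H′ = ⊕ z^{−v(d_i)/2} A′^{n_i}

is stable and self-dual. The automorphism √z ↦ −√z acts semilinearly on H′ and commutes with Φ₀. On H′/√z it induces the operator ϑ which is (−1)^{v(d_i)} on block i.

By Step 4 and Lemma 4, we have ∧²H′ ≅ ℋ ⊗ A′. The natural semilinear involution on the right side is trivial modulo √z. The two involutions differ by a Φ₀-automorphism, which is scalar on ∧²P for each generic constituent P. So ∧²ϑ is scalar on the part corresponding to ∧²P.

If P contains two blocks, then dim P ≥ 3 by Lemma 1(1). It follows that ϑ is scalar on P. Thus d_i/d_j has even valuation at every 𝔭, whenever blocks i and j lie in the same P.

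Since Λ is factorial, we can rescale so that all d_i are units. By (2.1) and normality, I_ij ⊂ 𝔪 for i ≠ j. So H = Λⁿ is a polarized lift of r̄ with character T.

**Step 6: return to finite level.** Let ℰ_N be the image of Λ[[Φ₀]] in ∏_χ End r_χ, and J_N the kernel. Pass to a subsequence along which the images of J_N stabilize in every finite quotient ring. The limit ideal is killed by T, so it acts trivially on H.

For large N, the module H/𝔪⁴ is therefore an ℰ_N-module, and T_N ≡ T modulo 𝔪⁴. The algebra ℰ_N is a lattice in a sum of copies of the r_χ. So H/𝔪⁴ inherits the FL property and the ramification of the r_χ. Take **r** = H/(ℓ, 𝔪⁴) and Π_y = Π_{χ_y}. ∎

## 5. Proof of Theorem B

### 5.1 Selmer groups

The group G_{F⁺} acts on ad r̄ by Lie algebra automorphisms, with c acting as −†. We have

ad r̄ = 𝔡 ⊕ ⨁_α 𝔬_α,

where α = {i,j} runs over pairs of distinct indices and 𝔬_α = W_ij ⊕ W_ji = Ind_F^{F⁺} W_ij.

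Let Sel(W) ⊂ H¹(F⁺, W) consist of the FL classes unramified outside Σ and ℓ. Let Sel*(W) ⊂ H¹(F⁺, W*(1)) be the dual Selmer group. We claim that

dim Sel(W) = dim Sel*(W) for W = 𝔡 and W = 𝔬_α.  (5.1)

Use the Greenberg–Wiles formula. Neither W nor W*(1) has invariants. The places in Σ contribute zero, by Lemma 2. Each ℓ-adic embedding of F⁺ contributes ∑ n_i(n_i−1)/2 or n_i n_j respectively, by regularity. Each real place contributes the negative of this, by oddness.

Let M be the field cut out by r̄ over F(ζ_{ℓ^∞}). By (T2) and inflation-restriction, classes with values in ad r̄ or its Tate dual are determined by their restrictions to G_M.

Let Y = k^{qn} be the tangent space of Λ/ℓ. In direction y, the derivative of **r** is an FL cocycle b(y) + ∑ x_α(y), with b(y) valued in 𝔡 and x_α(y) in 𝔬_α. It is linear in y, and

b(y)(τ_t) = y_t := ∑_a y_{t,a} p_{t,a}.

Since g_t has no fixed vector in 𝔬_α, we have H¹(F⁺_{v_t}, 𝔬_α) = 0. So x_α(y) lies in Sel_α := Sel(𝔬_α). Fix a linear space of cocycles representing Sel_α, and conjugate **r** so that the x_α(y) lie in it.

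### 5.2 The diagonal Selmer group vanishes

Let φ ∈ Sel*(𝔡), let g be a Taylor–Wiles element, and let p be an eigenprojection of r̄(g). Apply Proposition 3 with g₁ = g and with M₀ containing the field of φ. Take y equal to p at v₁ and zero elsewhere. Global reciprocity for b(y) and φ gives ⟨φ(g), p⟩ = 0.

Replacing g by gh with h ∈ G_M gives ⟨φ(h), p⟩ = 0. The projections p span 𝔡, by Lemma 1(4) and the perfectness of G⁺. So φ = 0, and by (5.1),

Sel(𝔡) = Sel*(𝔡) = 0.  (5.2)

### 5.3 An obstruction map

The following is a tame height pairing, in the spirit of Mazur and Tate. Put Ob_α = Sel*(𝔬_α)^∨, so that dim Ob_α = dim Sel_α. Define the FL module X_α = 𝔬_α ⊕ (𝔡 ⊗ Sel_α) by

g(o, d ⊗ x) = (go + [x(g), gd], gd ⊗ x).

The map Sel*(X_α) → Sel*(𝔬_α) is injective, by (5.2) and right exactness of the local conditions. The Greenberg–Wiles formula gives dim Sel*(X_α) = dim Sel(X_α) ≥ dim Sel_α. So the map is bijective. Write φ̃ for the lift of φ.

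Let g be a Taylor–Wiles element, and let d ∈ 𝔡 be fixed by g. Then d ⊗ x has a unique g-fixed lift z ∈ X_α. Define B_α(g,d): Sel_α → Ob_α by

⟨B_α(g,d)x, φ⟩ = ⟨φ̃(g), z⟩.

From now on M₀ contains the fields cut out by all X_α and all φ̃. Put B_α(y) = ∑_t B_α(g_t, y_t).

**Lemma 5.** *Let o be an FL cochain with values in 𝔬_α, unramified outside Σ, Q and ℓ. Suppose that, for some x_m ∈ Sel_α and y^m ∈ Y,*

o(gh) − o(g) − g·o(h) = ∑_m [x_m(g), g·b(y^m)(h)].

*Then ∑_m B_α(y^m)x_m = 0.*

*Proof.* The hypothesis says that (o, ∑ b(y^m) ⊗ x_m) is an FL cocycle with values in X_α. Its value at τ_t is the g_t-fixed lift of ∑_m y^m_t ⊗ x_m. Pair it with φ̃ and apply global reciprocity. Only the places in Q contribute. ∎

For cocycles x and b, the cochain f(g) = [x(g), b(g)] satisfies

f(gh) − f(g) − g·f(h) = [x(g), g·b(h)] − [b(g), g·x(h)].  (5.3)

### 5.4 Choosing the primes

**Lemma 6.** *The g_t can be chosen so that:*

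1. *the map B = (B_α): Y → ⨁ Hom(Sel_α, Ob_α) is surjective;*
2. *for some y⁰ ∈ 𝔽_ℓ^{qn}, every B_α(y⁰) is invertible;*
3. *there are nonzero y¹, y² ∈ 𝔽_ℓ^{qn} in ker B, supported on eigenlines in σ₁ and σ₂ respectively.*

*Proof.* Evaluate all x ∈ Sel_α and all φ ∈ Sel*(𝔬_α) on G_M. The two resulting 𝔽_ℓ[G_F]-modules have no common constituent, by Lemma 1(3) and the Tate twist. So the joint image of G_M is the product of the two images.

Take h, h′ ∈ G_M with x(h′) = 0 for all x. Put γ = h′hh′⁻¹h⁻¹. It acts trivially on X_α, and φ̃(γ) = (1−h)φ̃(h′). For an eigenprojection p of a Taylor–Wiles element g, we obtain

⟨(B_α(gγ,p) − B_α(g,p))x, φ⟩ = ⟨φ(h′), [x(h), p]⟩.  (5.4)

We claim that these differences span ⨁ Hom(Sel_α, Ob_α). Each 𝔬_α is irreducible, or is the sum of two non-isomorphic irreducible modules. By Lemma 1(2), all these irreducible summands V are distinct. So the evaluations at h span ⨁ Hom(Sel(V), V), and those at h′ span ⨁ Hom(Sel*(V), V*(1)). The p span 𝔡. It remains to show that [𝔡, V] has nonzero projection to V′, for any summands V and V′ of one 𝔬_α.

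This is clear if 𝔬_α is irreducible. Otherwise its summands are graphs V_± = {(w, ±f(w))}, where f: W_ij → W_ji is an isomorphism. We may assume n_i ≥ 2. An element d ∈ End σ_i sends (w, w′) to (dw, −w′d). The element d = 1 interchanges V₊ and V₋. If every d did so, then f(dw) = f(w)d for all d and w, and End σ_i would be commutative. This proves the claim.

Choose finitely many spanning differences C_m. For each, include the pair gγ, g among the g_t. The direction which is p at the first prime and −p at the second is 𝔽_ℓ-rational and maps to C_m. This proves (1).

By (5.4), each C_m has total rank at most n². So the nonzero polynomial ∏_α det(∑_m t_m C_{m,α}) has degree at most n² < ℓ in each variable. It is nonzero at some 𝔽_ℓ-point, which proves (2).

For (3), add two further pairs with γ = 1, taking p in End σ₁ and in End σ₂ respectively. ∎

Fix these g_t and apply Proposition 3.

### 5.5 The family is block diagonal to first order

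Given y, y′ ∈ Y, specialize **r** to k[u,u′]/(u², u′²) in the direction uy + u′y′. Extend it to G_{F⁺} using the polarization. Write it as exp(uκ + u′κ′ + uu′z)·r̄, where κ = b + x and κ′ = b′ + x′ are the derivatives in directions y and y′. Then z is FL, and

z(gh) − z(g) − g·z(h) = ½([κ(g), gκ′(h)] + [κ′(g), gκ(h)]).

Suppose x_β(y) = 0 for all β ≠ α. Then the brackets of x with x′ have no 𝔬_α-component. By (5.3), Lemma 5 applies to o = z_α + ½([x′_α, b] + [x_α, b′]). It gives

B_α(y)x_α(y′) + B_α(y′)x_α(y) = 0 for all y′.  (5.5)

Let D be the image of x: Y → ⨁ Sel_α, and D_α its projections. If x(y) = 0, then (5.5) shows that each B_α(y) kills D_α. So the surjection Y → ⨁ Hom(D_α, Ob_α) factors through D. Hence

dim D ≥ ∑ dim D_α · dim Ob_α ≥ ∑ dim D_α ≥ dim D.

Suppose some D_α is nonzero. Equality forces D = ⨁ D_β, and forces Sel_α and Ob_α to be lines. Choose y such that x(y) spans D_α. Taking y′ = y in (5.5) gives B_α(y) = 0. A general y′ then gives B_α(y′) = 0, contradicting Lemma 6(1). Therefore x(y) = 0 for all y.

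### 5.6 Splitting in characteristic zero

**Lemma 7.** *Let y ∈ 𝔽_ℓ^{qn}, and suppose every B_α(y) is invertible. Then r_y = ⨁ r_{y,i}, where r_{y,i} lifts σ_i and depends only on the coordinates of y belonging to σ_i.*

*Proof.* By §5.5, the off-diagonal blocks of χ_y(**r**) are divisible by ϖ². So its diagonal blocks are representations modulo ϖ⁴. Apply (T4) to tr r_y over 𝒪′, and put m_ij = ½ ord_ϖ(I_ij I_ji) for i ≠ j. By Proposition 3(b), every m_ij is at least 2.

Suppose some m_ij is finite, and choose α = {i,j} with m_ij minimal. For e ∉ α, relation (2.1) gives

ord_ϖ(I_ie I_ej) − ord_ϖ(I_ij) = m_ie + m_ej − m_ij ≥ 2.

We now use Ribet's construction. Keep the (i,i) and (j,j) blocks, divide the (i,j) block by a generator of I_ij, and reduce modulo ϖ². This defines an extension of ℰ-modules over 𝒪′/ϖ² = k[u]/(u²). It is FL, and it is non-split modulo u.

By Shapiro's lemma it gives an FL cocycle x + ux₁ in 𝔬_α[u]/(u²), for the action o ↦ go + u[b(y)(g), go]. After changing it by a coboundary, x is a nonzero element of Sel_α. By (5.3), Lemma 5 applies to x₁ + [x, b(y)]. It gives B_α(y)x = 0, a contradiction. So r_y is block diagonal.

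Each r_{y,i} is a polarized FL lift of σ_i to 𝒪′. Its inertia action at Q is prescribed by the coordinates of y belonging to σ_i. If two such lifts agree modulo ϖ^m, they differ modulo ϖ^{m+1} by a class in Sel(ad σ_i). This group is zero by (5.2), so the lift is unique up to isomorphism. ∎

### 5.7 Cancellation

Lemma 7 applies to y⁰, y⁰+y¹, y⁰+y² and y⁰+y¹+y². Adding y¹ changes only the first summand, and adding y² changes only the second. As in (1.1),

r_{y⁰} ⊕ r_{y⁰+y¹+y²} ≅ r_{y⁰+y¹} ⊕ r_{y⁰+y²}.

The summands r_{y,i} no longer appear. Comparing Frobenius eigenvalues and applying [JS], we get

Π_{y⁰} ⊞ Π_{y⁰+y¹+y²} ≅ Π_{y⁰+y¹} ⊞ Π_{y⁰+y²}.

All four representations are cuspidal, so Π_{y⁰} is isomorphic to Π_{y⁰+y¹} or to Π_{y⁰+y²}. But the local components of Π_y at Q determine y. This contradiction shows that s = 1, and proves Theorem B. ∎

## 6. Proof of Theorem A

After a quadratic base change and a twist, F is imaginary and π is conjugate self-dual. Fix a finite extension L/F, Galois over F⁺, over which the monodromy is connected for all λ.

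Choose λ₀, of large residue characteristic ℓ₀, such that ρ = ρ_{λ₀} has two properties.

- Its reduction is irreducible on G_{F(ζ_{ℓ₀})}. This holds for a set of positive density, by [PT, Theorem 1.7] and [BLGGT, Proposition 5.3.2].
- The image of G_L contains the image of a hyperspecial subgroup of the simply connected cover of the derived monodromy group over ℚ_{ℓ₀}. This holds for a set of density one [Lar, Theorem 3.17].

By regularity, ρ|G_L is a sum of distinct irreducible representations ρ₁, …, ρ_t, whose weights have multiplicity one. They are permuted transitively by G_F. Let 𝔷 ⊂ ad ρ be the span of their projectors, and 𝔤 ⊂ ad ρ the derived monodromy Lie algebra. Both are G_{F⁺}-summands.

**Oddness.** For a summand W of ad ρ, let e(W) be the number of its negative Hodge–Tate weights, summed over the embeddings of F⁺, minus ∑_{v|∞} dim W^{c_v}. By purity and the Greenberg–Wiles formula, e(W) ≤ dim H¹_f(F⁺, W).

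Since ρ is irreducible on G_{F(ζ_{ℓ₀^∞})}, we have H¹_f(F⁺, ad ρ) = 0 by [Th]. Also e(ad ρ) = 0. Therefore e(W) = 0 for every summand W.

For W = 𝔷, this says that every complex conjugation acts by −1. So each ρ_j is nondegenerate for each polarization pairing.

For W = 𝔤, each embedding contributes the number of positive roots. The fixed space of an involution of 𝔤 has at least this dimension, with equality only for a Chevalley involution. So every complex conjugation acts on 𝔤 by a Chevalley involution.

Thus all complex conjugations have the same image in Gal(F/F⁺) × S_t × Out(𝔤). The kernel of this homomorphism on G_{F⁺} defines a CM field F′ ⊂ L. Over F′, the representation ρ₁ is polarized and totally odd.

**Tensor factors.** Write ρ₁ = ⊗ ξ_j as a representation of the simple factors 𝔤_j that act on it nontrivially. Each dim ξ_j divides n. By [Ho, Theorem 4.6.3], the irreducible representations with all weights of multiplicity one are:

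- certain representations in type A;
- the standard, spin and half-spin representations in types B, C and D;
- representations of dimensions 7, 14, 27 and 56 of G₂, C₃, E₆ and E₇.

Our hypothesis excludes the last four, and the half-spin representations of D_m for m ≥ 5. Using triality and low-rank isomorphisms, we may assume that each 𝔤_j is classical, with standard representation V_j, and that ξ_j = V_j in types C and D.

The group G_{F′} acts on 𝔤_j by inner automorphisms, giving a homomorphism to PGL(V_j). We lift it following [Pa]. By Tate's theorem it has a lift with determinant of finite order. The conjugate of this lift is a finite-order twist of its dual. So its Sen weights at an embedding τ lie in a_τ + ℤ, for rational numbers a_τ with a_{τc} = −a_τ. A root of an algebraic Hecke character, taken up to finite order, has weights a_τ. Twisting gives a Hodge–Tate lift r_j.

The representation r_j has the following properties.

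- *It is regular.* In types C and D it is a tensor factor of ρ₁. In types A and B, differences of weights of V_j are multiples of roots.
- *It is potentially diagonalizable.* Above ℓ₀ the projective representation has a crystalline lift [Pa, §3.2], which we may take in the Fontaine–Laffaille range. The representation r_j is a twist of that lift by a de Rham character.
- *It is polarized and totally odd.* It has no self-twists, so its multiplier is c-invariant. A Chevalley involution has the form X ↦ −ᵗX for a symmetric form on V_j.
- *It is residually irreducible on G_{F′(ζ_{ℓ₀})}.* This follows from the hyperspecial image, and the same holds for ρ₁.

By [BLGGT, Theorem 4.5.1], ρ₁ and all the r_j become automorphic over one CM field F″, Galois over F. They therefore belong to compatible systems over F″.

**Conclusion.** Let ℓ be large, and let **S**_j be the group attached by (T1) to r̄_{j,λ}. In type A it is SL(V_j), by its rank. In the other types it is irreducible, by Theorem B. In type B it is then SO(V_j), being an irreducible subgroup of full rank. The group attached to ⨁ r̄_{j,λ} has rank ∑ rank 𝔤_j, so it is ∏ **S**_j.

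Put ξ = ⊗ ξ_j. Then ξ ⊗ ξ^∨ is an algebraic representation of the product of the groups GL(V_j), with GO(V_j) in place of GL(V_j) in type B. At λ₀ we have

ad ρ₁ ≅ (ξ ⊗ ξ^∨) ∘ (r_j)_j.

This is an identity between Frobenius eigenvalues, so it holds modulo λ up to semisimplification. For large ℓ, the group ∏ **S**_j acts projectively irreducibly through ξ. By (T1) and (T2), the right side then contains the trivial representation of G_{F″(ζ_ℓ)} exactly once. Hence ρ̄_{1,λ} is irreducible on G_{F″(ζ_ℓ)}.

Over F″, the system ρ_λ is the sum of t Galois conjugates of ρ_{1,λ}, since this holds at λ₀. Suppose two of their reductions agree on G_{F″(ζ_ℓ)}. Then they differ by a power of ε̄. They are polarized with the same multiplier, so this power has order dividing 2n. This is excluded for large ℓ by one fixed Frobenius element whose 2n-th power has distinct eigenvalues on ρ.

So the t summands are irreducible and distinct on G_{F″(ζ_ℓ)}. For large ℓ, the group G_{F(ζ_ℓ)} surjects onto Gal(F″/F), and so permutes them transitively. Therefore ρ̄_λ is irreducible on G_{F(ζ_ℓ)}. ∎
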